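# Solvable Galois groups on the line over a finite field

Claude

*Autonomous unpublished manuscript*

## 1. Are new constants needed?

The equation $Y^p-Y=t$ has coefficients in $\mathbb F_p$, is ramified only at $t=\infty$, and has a Galois group of order $p$. Over the algebraic closure of $\mathbb F_p$, every finite group generated by its $p$-subgroups comes from an equation ramified only at infinity. The known proofs, however, freely enlarge the field of constants. Is that necessary?

We shall prove that for solvable groups it never is.

## 2. The arithmetical conjecture

Let $k$ be a field with $q$ elements, of characteristic $p$. Let $K$ be its algebraic closure and $k_n$ its extension of degree $n$. Write $L_k$ and $L_K$ for the affine lines, and put
$$\Pi=\pi_1(L_k),\qquad \Pi^0=\pi_1(L_K).$$
The quotient $\Pi/\Pi^0$ is topologically generated by the Frobenius $F$.

For a finite group $G$, let $p(G)$ be the subgroup generated by the $p$-subgroups of $G$, and call $G$ *quasi-$p$* if $G=p(G)$. Every finite quotient of $\Pi^0$ is quasi-$p$. Hence $G/p(G)$ is cyclic whenever $G$ is a quotient of $\Pi$. Abhyankar [A3, §16] proposed the converse.

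**Affine Arithmetical Conjecture.** *Every finite group $G$ with $G/p(G)$ cyclic is the Galois group of an extension of $k(t)$ ramified only at infinity.*

We shall ask for slightly more. Say that $G$ **occurs** over $k$ if some surjection $\Pi\to G$ carries $\Pi^0$ onto $p(G)$. This means that the covering has as few new constants as possible. Cyclic groups of order prime to $p$ occur, and a quotient of a group which occurs also occurs.

## 3. Some history

The conjecture of [A1] says, for the line, that all quasi-$p$ groups are quotients of $\Pi^0$. In [A2] Abhyankar verified it by explicit equations for the alternating groups in odd characteristic, the symmetric groups in characteristic two, and $\mathrm{PSL}(2,q)$. Serre [S2] proved it for solvable groups and Raynaud [R] for all groups. Harbater [H1] then treated all affine curves.

The arithmetical conjecture has remained open; see [HOPS, §5]. The equations of Abhyankar and his collaborators give many classical groups. Bary-Soroker, Entin and Fehm [BEF] and Entin and Pirani [EP] settled the alternating and symmetric groups of degree at least $p$, for odd $p$. Shafarevich's theorem realizes every solvable group over $k(t)$, but its proof [SW] keeps adding ramified primes.

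Serre's argument rests on the vanishing of $H^2(\Pi^0,-)$, and this fails for $\Pi$. Let $\ell\ne p$ be a prime and $M$ a finite $\mathbb F_\ell[\Pi]$-module without $\Pi^0$-invariants. Then $H^1(\Pi,M)$ and $H^2(\Pi,M)$ are the kernel and cokernel of $F-1$ on one finite-dimensional space. Thus every new generator brings a new obstruction with it.

## 4. Unramified coverings

**Solvable Theorem.** *Over every finite field of characteristic $p$, every finite solvable group $G$ with $G/p(G)$ cyclic occurs. In particular, the Affine Arithmetical Conjecture holds for all solvable groups.*

The main step does not assume solvability.

**Split Extension Theorem.** *Let $\rho:\Pi\to H$ be a surjection onto a finite group, and put $H^0=\rho(\Pi^0)$. Let $H$ act on a finite $\ell$-group $Q$, where $\ell\neq p$ and $Q=[Q,H^0]$. Then the pullback of $\rho$ by a suitable polynomial in $k[t]$ lifts to a surjection $\Pi\to Q\rtimes H$ which carries $\Pi^0$ onto $Q\rtimes H^0$.*

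**First Corollary.** *Every solvable quasi-$p$ group is the Galois group of a geometrically connected unramified covering of the affine line over $\mathbb F_p$, and hence over every field of characteristic $p$.*

**Second Corollary.** *Every solvable group of order prime to $p$ is the Galois group of a geometrically connected unramified covering, over $\mathbb F_p$, of the smooth projective model of some curve $y^p-y=f(x)$. For $p=2$ this includes, by Feit–Thompson, every group of odd order.*

**Third Corollary.** *Let $G=N\rtimes H$ with $N$ nilpotent and $N\subset p(G)$. If $H$ occurs, then so does $G$. For example, when $p$ is odd, $H$ may be any alternating or symmetric group of degree at least $\max(p,5)$.*

**Fourth Corollary.** *Suppose $G$ has least order among the groups with $G/p(G)$ cyclic which do not occur over $k$. Then $G$ has no nontrivial normal $p$-subgroup, and the solvable radical of $p(G)$ lies in the Frattini subgroup $\Phi(G)$.*

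We do not prove the full conjecture, and we obtain no new simple groups.

The plan is to pull back along the infinite tower of lines
$$t=(u^{q^n}-u)^d,\qquad u=u_j^{\ell^j}\quad(j=0,1,2,\dots).$$
At each level $H^1$ and $H^2$ have the same dimension. All of $H^1$ persists up the tower, while for suitable $d$ and $n$ the limit of $H^2$ is smaller by any prescribed factor (§10). This rests on a monodromy computation (§§6–8), which is where we use the classification of finite simple groups. We first show that such an imbalance is enough.

## 5. Shrinking in one step

Let $H$ be a finite group with a normal subgroup $H^0$. Call a simple $\mathbb F_\ell[H]$-module *active* if $H^0$ acts nontrivially on it. An active module has no nonzero $H^0$-invariants.

Killing obstructions with surplus generators is Shafarevich's idea, and [SW] carries it out by the Chevalley–Warning theorem, following Sonn. We need a version in which the surplus is linear in the number of obstructions.

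**Shrinking Lemma.** *Let $H$ act on a finite $\ell$-group $Q=[Q,H^0]$. There is a constant $C$ with the following property. Let $\Delta$ be a profinite group, $\Delta^0$ a closed normal subgroup, and $\rho:\Delta\to H$ a surjection with $\rho(\Delta^0)=H^0$. Suppose that*
$$\beta=\sum_Z\dim H^2(\Delta,Z)$$
*is finite, where $Z$ runs over the simple $\mathbb F_\ell[H]$-modules. Suppose also that $\dim H^1(\Delta,M)\ge C(\beta+1)$ for all active $M$. Then $\rho$ lifts to $\varphi:\Delta\to Q\rtimes H$ with $\varphi(\Delta^0)=Q\rtimes H^0$.*

To prove this, map a free profinite group $\mathfrak F$, on a basis converging to $1$, onto $\Delta$. Choose a minimal closed subgroup $\tilde\Delta\subset\mathfrak F$ mapping onto $\Delta$, and let $R$ be the kernel of $\tilde\Delta\to\Delta$. Put $J=\Delta^0\cap\ker\rho$, with inverse image $\tilde J$ in $\tilde\Delta$.

*There are few relations.* Every cocycle $y:\tilde\Delta\to Z$ vanishes on $R$. Otherwise $y(R)=Z$, and $y^{-1}(0)$ would be a proper closed subgroup mapping onto $\Delta$. By inflation–restriction, $\mathrm{Hom}_{\tilde\Delta}(R,Z)$ therefore embeds in $H^2(\Delta,Z)$. So we can choose $r_1,\dots,r_\beta\in R$ such that no nonzero equivariant homomorphism from $R$ to any $Z$ kills them all.

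Any lift $\varphi:\tilde\Delta\to Q\rtimes H$ of $\rho$ which kills the $r_i$ then kills $R$. Indeed, if the $\ell$-group $\varphi(R)$ were nontrivial, it would have a simple $\varphi(\tilde\Delta)$-module as a quotient. The normal $\ell$-subgroup $\varphi(\tilde\Delta)\cap Q$ acts trivially on that module, so the module would be one of the $Z$.

*There are many solutions.* Let $\Sigma$ be a finite subset of the basis. For $x\in Q^\Sigma$ define $\varphi_x:\mathfrak F\to Q\rtimes H$ on the basis by $\gamma\mapsto(x_\gamma,\rho(\gamma))$, where $x_\gamma=1$ for $\gamma\notin\Sigma$. As there are finitely many $x$, each $r_i$ may be replaced by an ordinary word having the same images. So $\varphi_x(r_i)$ is a fixed product of $H$-translates of the $x_\gamma^{\pm1}$.

Identify $Q$ as a set with $\mathbb F_\ell^a$, and embed it as a group in the unitriangular matrices of size $|Q|$. Each factor of our product is $1$ plus a strictly triangular matrix, whose entries are polynomials in $x$ of degree at most $a\ell$. The entries of the product thus have degree at most $a\ell|Q|$, however long the product is.

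Warning's second theorem [War] says that if a polynomial system over $\mathbb F_\ell$ has a solution, and its degrees sum to $D$, then at least a proportion $\ell^{-D}$ of all points are solutions. Here $x=1$ is a solution. So at least a proportion $\ell^{-C'\beta}$ of the $\varphi_x$ kill $R$, where $C'=a\ell|Q|^3$.

*Few choices have small image.* If $\varphi_x(\tilde J)\ne Q$, its image in $Q/\Phi(Q)$ is a proper $H$-submodule. It is then killed by one of the boundedly many equivariant surjections $\pi:Q\to M$ with $M$ simple, and $M$ is active because $Q=[Q,H^0]$.

The restriction of $\pi\varphi_x$ to $\tilde J$ depends linearly on $\pi(x)\in M^\Sigma$. The kernel of $H^1(\Delta,M)\to\mathrm{Hom}(J,M)$ is $H^1(\Delta/J,M)$. It embeds in $H^1(H^0,M)$ and so has dimension at most $|H|^2$. Also, every cocycle on $\mathfrak F$ vanishes on almost all of the basis. Hence for large $\Sigma$ the linear map $M^\Sigma\to\mathrm{Hom}(\tilde J,M)$ has rank at least $C(\beta+1)-|H|^2$.

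The proportion of $x$ with $\varphi_x(\tilde J)\neq Q$ is therefore at most $C''\ell^{-C(\beta+1)}$, where $C''$ depends only on $H$ and $Q$. For large $C$ this is less than $\ell^{-C'\beta}$. So some $\varphi_x|_{\tilde\Delta}$ descends to $\Delta$ and maps $J$ onto $Q$. ∎

## 6. The eigenvalue one in classical groups

For a linear map $x$, let $\mathrm{fix}(x)$ and $\mathrm{alg}(x)$ be the geometric and algebraic multiplicities of the eigenvalue $1$.

Let $U$ be a vector space over a finite field $\mathbb F_0$ of characteristic $\ell$. Give it the zero form, or a nondegenerate alternating or hermitian form, or a quadratic form with nondegenerate polar form. Let $S$ be $\mathrm{SL}(U)$, $\mathrm{Sp}(U)$, $\mathrm{SU}(U)$ or $\Omega(U)$ accordingly.

**Eigenvalue Lemma.** *Let $E$ be a positive multiple of $|\mathbb F_0|-1$, and let $\dim U$ be large.*

(a) *At least a proportion $1/(2|\mathbb F_0|)$ of the elements of $S$ have the eigenvalue $1$.*

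(b) *On every coset of $S$ in the group of similarities, the average of $\mathrm{alg}(x^E)$ is bounded in terms of $E$ and $\mathbb F_0$.*

By Witt's theorem, $S$ has one orbit on nonzero singular vectors and at most $2|\mathbb F_0|$ orbits on pairs of them. The number of such vectors fixed by $x\in S$ thus has mean $1$ and mean square at most $2|\mathbb F_0|$. Cauchy–Schwarz gives (a).

For (b), note that $h=x^E$ is an isometry. We claim that if $\mathrm{alg}(h)\ge4E+6$, then $\ker(h-1)$ contains a nonzero $x$-stable totally singular subspace.

If $h$ has a unipotent Jordan block of size at least $3$, take $\ker(h-1)\cap\mathrm{im}(h-1)^2$. This works because $\ker(h-1)\perp\mathrm{im}(h-1)$, and because the quadratic form, if there is one, takes the value $-\langle v,y\rangle$ at $v=(h-1)y$.

Otherwise $\mathrm{fix}(h)>2(E+1)$. Chevalley's theorem over $\mathbb F_\ell$ gives a nonzero singular $v\in\ker(h-1)$ with $\langle v,x^iv\rangle=0$ for $0\le i<E$. Take the span of the $x^iv$. This proves the claim, and a minimal subspace of this kind has dimension at most $E$.

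Apply the claim repeatedly to quotients $W^\perp/W$. If $\mathrm{alg}(h)\ge 2j+4E+6$, we get an $x$-stable totally singular subspace $W$ on which $h$ is unipotent, of dimension $i$ with $j\le i<j+E$.

Since $i<\frac12\dim U-3$, the group $S$ is transitive on totally singular $i$-spaces, and the stabilizer of $W$ induces at least $\mathrm{SL}(W)$. So the average number of such $W$ of dimension $i$ is at most $|\mathbb F_0|$ times the proportion of $y\in\mathrm{GL}_i(\mathbb F_0)$ with $y^E$ unipotent.

There are at most $(i+1)^E$ classes for the semisimple part of $y$, and its centralizer is a product of at most $E$ general linear groups. The proportion of unipotent elements in $\mathrm{GL}_a(\mathbb F_b)$ is $b^{a^2-a}/|\mathrm{GL}_a(\mathbb F_b)|\le4b^{-a}$. The proportion of our $y$ is therefore at most $4^E(i+1)^E2^{-i}$. Summing over $i$ and $j$ gives (b). ∎

## 7. A Fourier transform

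In this section and the next we work over $K$. Let $\mathbb F$ be a finite field of characteristic $\ell\ne p$ containing the $p$-th roots of unity. On a line with coordinate $x$, let $\psi_a$ be the rank one $\mathbb F$-sheaf given by $y^p-y=ax$ and a fixed nontrivial character of $\mathbb F_p$. For slopes, Swan conductors and the Grothendieck–Ogg–Shafarevich (GOS) formula, see [K, Chapters 1–2].

Fix a nonconstant, absolutely irreducible lisse $\mathbb F$-sheaf $Z$ on the $t$-line. Let $z$ be its rank, $\sigma_1,\dots,\sigma_z$ its slopes at infinity, and $w=\sum\sigma_i$. Let $\sigma$ be the least positive slope; there is one because the line has no nontrivial tame coverings.

For large $d$ prime to $p$, let $Z_d$ be the pullback of $Z$ by $t=v^d$. Its slopes are the $d\sigma_i$. It has the same monodromy group as $Z$, since the map is totally ramified at $0$. Let $\mathcal V$ be its Fourier transform, the sheaf on the $b$-line with stalks
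$$\mathcal V_b=H^1_c(L_K,Z_d\otimes\psi_b).$$
Let $V$ be the restriction of $\mathcal V$ to $b\ne0$. There $Z_d\otimes\psi_b$ is totally wild, so $H^1_c=H^1$. We need four facts.

(1) $V$ is lisse and absolutely irreducible, of rank $N=\sum_{\sigma_i>0}(d\sigma_i-1)$. The sheaf $\mathcal V$ is its direct image on the whole line, and $\dim\mathcal V_0=dw-z$.

(2) $-\chi_c(L_K,\mathcal V\otimes\psi_a)=z$ for all $a\in K$.

(3) The slopes of $V$ at infinity are the numbers $d\sigma_i/(d\sigma_i-1)$ with $\sigma_i>0$. They lie in $(1,2]$, and the Swan conductor is $dw$.

(4) $V$ is tame at $0$.

Facts (1) and (2) follow from GOS, Fourier inversion, and the preservation of simple perverse sheaves, which hold also with finite coefficients; see [L, §1] and [K, Chapter 8].

For $\ell$-adic coefficients, (3) is Laumon's stationary phase theorem [L, 2.3.3.1 and 2.4.3]. To transfer it, use Brauer's theorem to write $Z$ as an integral combination of reductions of $\ell$-adic representations of its finite monodromy group. For large $d$ their pullbacks have no slope $1$. So their transforms on $b\neq0$ commute with reduction, as do slope decompositions.

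Finally, GOS together with (1)–(3) shows that the Swan conductor at $0$ is zero, which is (4).

The next lemma will keep $V$ away from permutation representations.

**Digit Lemma.** *Let $h:X\to L_K$ be a finite separable map from a smooth connected curve. Let $W$ be a sheaf on $X$ of generic rank $\nu\geq1$ without punctual sections. Suppose $-\chi_c(L_K,h_*W\otimes\psi_a)\le B$ for all $a$. Then either $\nu\deg h$ is a sum of at most $B(B+2)$ powers of $p$, or $h$ is Galois with an elementary abelian $p$-group, all of whose characters have the form $\psi_a$.*

To see this, expand $h$ at each pole $x$ in a local parameter. Let $m_x$ be the largest prime-to-$p$ part of an exponent occurring in the polar part. In the Artin–Schreier reduced form of $ah$, the coefficient of order $m_x$ is an additive function of $a$ with finite kernel. Hence $h^*\psi_a$ has slope $m_x$ at $x$ for all $a$ outside a finite subgroup.

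For a given irreducible local constituent of $W$ at $x$, the $a$ for which its twist has slope less than $m_x$ lie in one coset of this subgroup. Choose $a$ outside all these cosets. If $g$ is the genus of $X$, then GOS on $X$ gives
$$\nu\Big(2g-2+\sum_x(1+m_x)\Big)\le B .$$

If the bracket is positive, then $\nu\le B$ and $\sum m_x\le B+2$. The pole order at $x$ is a sum of at most $m_x$ powers of $p$, so we have the first alternative. Otherwise $g=0$ and there is one pole, with $m_x=1$. Then $X$ is a line and $h$ is an additive polynomial plus a constant, which gives the second alternative. ∎

## 8. The monodromy group

Let $\Gamma\subset\mathrm{GL}_N(\mathbb F)$ be the monodromy group of $V$. We first exclude induced and tensor structures and then apply the classification. This follows a strategy familiar from [Su], [PG] and [KT].

Write $\sigma=\sigma'/\sigma''$ in lowest terms. Fix a number $\lambda$, and call $d$ *admissible* if $p\nmid d$ and the $p$-part of $d\sigma'-\sigma''$ is at most $\lambda$.

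**Monodromy Theorem.** *There is an integer $C_1=C_1(Z,\mathbb F,\lambda)$ such that the following hold for all admissible $d$ outside a set of density zero.*

(a) *The average of $\mathrm{fix}$ over $\Gamma$ is at least $1/C_1$.*

(b) *The average of $\mathrm{alg}$ over $\Gamma$ is at most $C_1$.*

(c) *$\Gamma$ has index at most $C_1$ in its normalizer in $\mathrm{GL}_N(\mathbb F)$.*

In the proof, "bounded" means bounded independently of $d$, and we discard sets of $d$ of density zero as we go. Note that $N$ is a linear function of $d$, and that sums of boundedly many powers of $p$ have density zero. Until the last step we extend scalars to $\overline{\mathbb F}$.

*First step: a large elementary abelian subgroup.* The greatest slope of $V$ at infinity is $s=d\sigma'/(d\sigma'-\sigma'')$. Let $\varepsilon$ be the prime-to-$p$ part of its denominator. By admissibility $(d\sigma'-\sigma'')/\varepsilon$ is bounded, and so is $N/\varepsilon$. Let $\omega$ be the order of $p$ modulo $\varepsilon$.

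Kurlberg and Pomerance [KP, Theorem 1] show that, for any function $\eta(n)\to0$, the order of $p$ modulo the prime-to-$p$ part of $n$ is at least $n^{1/2+\eta(n)}$ for all $n$ outside a set of density zero. So we may assume
$$\omega\ge100\sqrt N,\qquad \mathrm{ord}_d(p)\ge\sqrt d .$$

Let $I\subset\Gamma$ be an inertia group at infinity, with lower ramification groups $I_i$, and let $A=I_j$ be the last nontrivial one. By Herbrand's formula,
$$s=\frac{j|A|}{|I|}+\sum_{1\le i<j}\frac{i\,(|I_i|-|I_{i+1}|)}{|I|}.$$

Each $I_i/I_{i+1}$ with $i\geq1$ embeds in the additive group $K$. The group $I$ acts on it through $\theta^i$, for a faithful character $\theta$ of $I/I_1$ [S1, IV §2]. Hence $[I:I_1]$ divides $i([I_i:I_{i+1}]-1)$, and the sum above lies in $\mathbb Z[1/p]$. It follows that $\theta^j$ has order $\varepsilon$.

Thus $A$ is a vector space over $\mathbb F_p(\mu_\varepsilon)$ on which $I$ acts through the full group of scalars $\mu_\varepsilon$. This has two consequences.

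(5) In any quotient of $\Gamma$, the image of $A$ is trivial or has rank at least $\omega$.

(6) Every nontrivial character of $A$ has multiplicity at most $N/\varepsilon$ in $V$.

*Second step: $\Gamma$ is primitive.* Otherwise $\mathcal V=h_*W$ with $\deg h>1$ and $\nu\deg h=N$. By (2) and the Digit Lemma, after discarding some $d$, we get $V\cong V\otimes\psi_a$ for some $a\ne0$.

The $a$ with this property form an additive group. It is stable under $\mu_d$, because $Z_d$, and hence $V$, is invariant under $\mu_d$. So it has at least $p^{\sqrt d}$ elements. But each such $\psi_a$ occurs in $V\otimes V^\vee$, which has rank $N^2$. This is impossible for large $d$.

*Third step: a large normal component.* By primitivity, normal subgroups act homogeneously, and abelian normal subgroups lie in the group $\Gamma_0$ of scalars in $\Gamma$. So the Fitting subgroup has class at most two, and its quotient by $\Gamma_0$ has order at most $N^2$. There are at most $\log_2N$ components, that is, subnormal quasisimple subgroups.

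Let $\Gamma_1$ be the product of $\Gamma_0$ and the components. It consists exactly of the elements which centralize the Fitting subgroup and induce inner automorphisms on the product of the components. For nonabelian simple groups $T$ the classification gives $|\mathrm{Out}\,T|=O(\log|T|)$, which here is $O(N^2)$. Counting automorphisms, we get
$$\log[\Gamma:\Gamma_1]=O(\log^2N).$$
Hence $A\subset\Gamma_1$ by (5). Also $A\not\subset\Gamma_0$, since $I$ acts nontrivially on $A$.

An elementary abelian $p$-subgroup of $\mathrm{PGL}_n(\overline{\mathbb F})$ has rank at most $3n$. Indeed, the radical of its commutator pairing is diagonalizable and has index at most $n^2$.

Now $A$ projects nontrivially to the product of the simple quotients of some conjugacy class of components. Suppose there are $i$ of these, each acting with irreducible constituents of dimension $n$. Then $n^i\le N$, and (5) gives
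$$100\sqrt N\le\omega\le3in\le3iN^{1/i}.$$
For large $N$ this forces $i=1$. Call this normal component $S$.

Write $V=V_1\otimes V_2$, where $S$ acts irreducibly on $V_1$ and trivially on $V_2$, and $\Gamma$ acts projectively on both. Then $\nu=\dim V_2=N/n$ satisfies $3\nu\le9N/\omega<\omega$. By (5), $A$ acts on $V_2$ by scalars. By (6), $\nu\le N/\varepsilon$, so $\nu$ is bounded.

*Fourth step: identifying $S$.* The simple quotient of $S$ has $p$-rank at least $100\sqrt n$, and $n=\dim V_1$ is large. So it is not sporadic. It is not of Lie type in characteristic other than $\ell$, since for those groups the Landazuri–Seitz bounds [LS] give $\log|S|=O(\log^2n)$.

Suppose it is alternating of degree $\kappa$, so that $\kappa\ge100\sqrt n$. For large $\kappa$, the only nontrivial irreducible projective representation of dimension less than $\kappa(\kappa-5)/4$ is the fully deleted permutation module [J], [Wag]. So this is $V_1$. It extends to $\Gamma$ through $\Gamma\to\mathrm{Sym}(\kappa)$, and $V_2$ becomes a linear representation of $\Gamma$.

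Let $h:X\to L_K$ be the covering of degree $\kappa$ given by this permutation action, and let $W$ be the direct image of $h^*V_2$ on $X$. Away from $0$, the sheaf $h_*W$ has a filtration with quotients $V$ and one or two copies of $V_2$. It is tame at $0$, so its stalk there has dimension at least $\dim\mathcal V_0$. The slopes of $V_2$ at infinity are at most $2$. Therefore
$$-\chi_c(L_K,h_*W\otimes\psi_a)\le(dw+4\nu)-(dw-z)=z+4\nu .$$
By the Digit Lemma, $\kappa\nu$ is a sum of boundedly many powers of $p$. Since $|N-\kappa\nu|\le2\nu$, we may discard these $d$.

So $S$ is of Lie type in characteristic $\ell$. Exceptional types have projective representations of bounded dimension, and hence bounded $p$-rank. Thus $S$ is classical, with a natural module $U$ of dimension $\delta\ge\omega/3$, and $n\le\delta^2/1000$. For large $\delta$, every nontrivial irreducible projective module in characteristic $\ell$ of dimension at most $\delta^2/4$ is the natural one, up to automorphisms [KL, 5.4.11]. Hence $S$ is one of the groups of §6, over some field $\mathbb F_0$, and $V_1=U\otimes\overline{\mathbb F}$.

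*Last step.* The restriction of $V$ to $S$ is homogeneous and defined over $\mathbb F$. So the traces of $V_1$ lie in $\mathbb F$, whence $\mathbb F_0\subset\mathbb F$ and $V=U\otimes_{\mathbb F_0}\mathbb F^\nu$.

By Skolem–Noether, every element of $\mathrm{GL}_N(\mathbb F)$ normalizing $S$ has the form $x\otimes y$, with $x$ a similarity of $U$ and $y\in\mathrm{GL}_\nu(\mathbb F)$. So $S$ has bounded index in its normalizer. It is then the only large component of $\Gamma$, hence characteristic in $\Gamma$. This gives (c), and part (a) of the Eigenvalue Lemma gives (a).

Let $E$ be the exponent of $\mathrm{GL}_\nu(\mathbb F)$. Then $\mathrm{alg}(x\otimes y)\le\nu\,\mathrm{alg}(x^E)$, and part (b) of that lemma gives (b). ∎

## 9. A semilinear lemma

Let $\Lambda=\mathbb F'[[T]]$, where $\mathbb F'$ is a finite field. Let $\gamma$ be an $\mathbb F'$-automorphism of $\Lambda$ of infinite order with $\gamma(T)\equiv T\pmod{T^2}$.

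**Semilinear Lemma.** *If $\phi$ is a $\gamma$-semilinear automorphism of a free $\Lambda$-module $D$ of finite rank, then*
$$\dim_{\mathbb F'}D^\phi\le\mathrm{alg}(\phi\mid D/TD).$$

Indeed, the fixed field of $\gamma$ in $\mathbb F'((T))$ is $\mathbb F'$. Otherwise $\gamma$ would fix a subfield $\mathbb F'((y))$ of finite index, and so would have finite order. By the usual argument with a shortest relation, an $\mathbb F'$-basis of $D^\phi$ is then independent over $\Lambda$.

Let $D''$ be its $\Lambda$-span, and let $D'$ be the saturation of $D''$ in $D$. Then $D'/TD'$ embeds in $D/TD$ and has dimension $\dim D^\phi$. It is also a subquotient of $T^{-a}D''/TD''$ for some $a$, and there $\phi$ is unipotent. ∎

## 10. The tower

We now prove the Split Extension Theorem, and may assume $Q\neq1$. Splitting cohomology into Frobenius orbits of Kummer or Artin–Schreier characters is a method of Ulmer [U] and Pries–Ulmer [PU]. Frobenius acting on the Iwasawa module of a geometric tower appears in Ellenberg [E]. We use all three together.

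**The choices.** Let $\mathbb F$ be a finite splitting field for $H^0$, of characteristic $\ell$, containing the $p$-th roots of unity. The nontrivial simple $\mathbb F[H^0]$-modules give finitely many sheaves $Z$ as in §7.

Choose $d_1$ prime to $p$ with all $d_1\sigma>1$. Choose a power $\lambda>1$ of $p$ dividing none of the numbers $d_1\sigma'-\sigma''$. Every $d\equiv d_1\pmod\lambda$ is then admissible for every $Z$. Let $C_1$ serve in the Monodromy Theorem for all of them, and put
$$e_0=C_1!,\qquad C_2=2|H|C_1 .$$
These constants are fixed before the following choices, which are made in order.

1. Take a large integer $c$.
2. Take a multiple $m>\max(6,\ell)$ of $[H:H^0]$ with $q^m\equiv1\pmod{\ell^c}$.
3. By Zsigmondy's theorem, take a prime $r$ modulo which $q$ has order $m$. Then $r>m>\ell$. Put $d_0=r\ell^c$, a divisor of $q^m-1$.
4. Take a large $d\equiv d_1\pmod\lambda$, divisible by $d_0$, outside the exceptional sets of the Monodromy Theorem.
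5. Put $e=e_0e_1$ and $n=me$, where $e_1$ is a prime tending to infinity. The $O$-constants below are independent of $e_1$.

Let $X_j$ be the line over $k$ with coordinate $u_j$, where
$$t=v^d,\qquad v=u_0^{q^n}-u_0,\qquad u_j=u_{j+1}^\ell .$$
The maps $X_{j+1}\to X_j$ are totally ramified at $0$, so they are surjective on arithmetic and geometric fundamental groups. Let $\Delta$ and $\Delta^0$ be the respective inverse limits.

We have $\rho(\Delta^0)=H^0$, and hence $\rho(\Delta)=H$. Only the step from $v$ to $u_0$ needs comment. Its nontrivial characters have Swan conductor $1$, whereas characters pulled back from the $t$-line have Swan conductor divisible by $d$. So this step is linearly disjoint from the $H^0$-covering.

If a simple module $Z$ is not active, then $H^1(X_{j,K},Z)=0$. So $H^2(X_j,Z)=0$ for all $j$, and $H^2(\Delta,Z)=0$. From now on let $M$ be active, and extend its scalars to $\mathbb F'=\mathbb F(\mu_r)$.

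**The bottom level.** The Artin–Schreier step gives
$$H^1(X_{0,K},M)=\bigoplus_{b\in k_n}M_b,$$
where $M_b$ is the $H^1$ of $M\otimes\psi_b$ on the $v$-line over $K$. The Frobenius $F$ permutes the summands by $b\mapsto b^q$. The group $\mu_{d_0}$ acts by scaling $u_0$, which fixes $t$, and it permutes the summands by scaling $b$. This action commutes with $F^m$.

Over $k_m$, the sheaf $M$ is a direct sum of between $1$ and $|H|$ of our sheaves $Z$. So for $b\ne0$ the space $M_b$ is a sum of stalks of their transforms $V$, with $F^n$ acting as the Frobenius at $b$.

By part (c) of the Monodromy Theorem and the choice of $e_0$, each $V$ has the same monodromy group over $k_n$ as over $K$. Chebotarev's theorem, with parts (a) and (b), now gives for large $e_1$
$$\sum_{b\in k_n^*}\mathrm{fix}(F^n\mid M_b)\ge \frac{q^n}{C_2},\qquad \sum_{b\in k_n^*}\mathrm{alg}(F^n\mid M_b)\le C_2q^n. \tag{7}$$

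Call $b$ *generic* if $k(b^{d_0})=k_n$. All but $O(q^{n/2})$ of the $b$ are generic.

**There are many generators.** The space $H^1(\Delta,M)$ contains $H^1(X_0,M)=H^1(X_{0,K},M)^F$. A generic $F$-orbit has length $n$ and contributes $\mathrm{fix}(F^n\mid M_b)$ to its dimension. By (7),
$$\dim H^1(\Delta,M)\ge\frac{q^n}{C_2n}-O(q^{n/2}). \tag{8}$$

**There are few obstructions.** Put $\mathcal A=\varinjlim H^1(X_{j,K},M)$, and let $D$ be its dual. The group $H^2(\pi_1(X_j),M)$ embeds in $H^2(X_j,M)$, which is the space of $F$-coinvariants of $H^1(X_{j,K},M)$. Passing to the limit,
$$\dim H^2(\Delta,M)\le\dim D^F .$$

Let $X_j^*$ be $X_j$ with the origin removed. Each transition map multiplies residues at the origin by $\ell$, and so kills them. Hence also $\mathcal A=\varinjlim H^1(X^*_{j,K},M)$.

The group $\varprojlim\mu_{d_0\ell^j}=\mu_r\times\mathbb Z_\ell(1)$ acts on the tower, fixing $t$. Let $\xi$ generate $\mathbb Z_\ell(1)$, and put $T=\xi-1$. The punctured tower is Galois over $X^*_{0,K}$, with group generated by $\xi^{\ell^c}$.

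The sheaf $M$ has no sections on the geometric tower, and $H^2(X^*_{0,K},M)=0$. By the Hochschild–Serre sequence, $T^{\ell^c}=\xi^{\ell^c}-1$ is therefore surjective on $\mathcal A$, with the finite kernel
$$B=H^1(X^*_{0,K},M).$$
Consequently $D$ is free of finite rank over $\Lambda=\mathbb F'[[T]]$.

Decompose $D=\bigoplus D_\chi$ according to the characters $\chi$ of $\mu_r$ on $\mathcal A$. Then $D_\chi/TD_\chi$ is dual to the subspace $B^\chi$ of $B$ on which $\mu_r$ acts by $\chi$ and $\mu_{\ell^c}$ acts trivially.

The Frobenius permutes the nontrivial $\chi$ in orbits of length $m$. Its power $F^m$ is semilinear for $1+T\mapsto(1+T)^{q^m}$, an automorphism satisfying the hypotheses of §9. Since $1+(r-1)/m\le2r/m$, the Semilinear Lemma gives
$$\dim D^F\le\frac{2r}{m}\,\max_\chi\,\mathrm{alg}(F^m\mid B^\chi). \tag{9}$$

The sum of the generic $M_b$ has codimension $O(q^{n/2})$ in $B$. Under $\mu_{d_0}$ and $F^m$ together, the generic $b$ fall into orbits of length $d_0e$. Each orbit contributes $e$ copies of $M_b$ to $B^\chi$, and these are permuted cyclically by $F^m$.

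The characteristic polynomial of $F^m$ on this contribution is $P_b(X^e)$, where $P_b$ is that of $F^n$ on $M_b$. The root $1$ of $X^e-1$ has multiplicity equal to the $\ell$-part of $e$, which is at most $e_0$. So (7) yields
$$\mathrm{alg}(F^m\mid B^\chi)\le\frac{e_0C_2q^n}{d_0e}+O(q^{n/2}).$$
Insert this in (9), and recall that $d_0=r\ell^c$ and $n=me$. We obtain
$$\dim H^2(\Delta,M)\le\frac{2e_0C_2}{\ell^c}\cdot\frac{q^n}{n}+O(q^{n/2}). \tag{10}$$

**Summary about the tower.** There are at most $|H|$ simple modules. By (8) and (10), for large $e_1$ every active $M$ satisfies
$$\dim H^1(\Delta,M)\ge\frac{\ell^c}{4e_0C_2^2|H|}\,(\beta+1).$$
The denominator was fixed before $c$ was chosen. So for large $c$ the Shrinking Lemma gives a lift $\Delta\to Q\rtimes H$ carrying $\Delta^0$ onto $Q\rtimes H^0$. It factors through some $\pi_1(X_j)$, and $X_j$ is an affine line over $k$. This proves the Split Extension Theorem. ∎

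## 11. Induction on the group

Kernels of $p$-power order are handled by a well-known argument; compare [S2] and [H2].

**Wild Kernel Lemma.** *If $P$ is a normal $p$-subgroup of $G$ and $G/P$ occurs, then $G$ occurs.*

We may assume that $P$ is minimal normal. Given a realization $\rho:\Pi\to G/P$, view $P$ as a lisse $\mathbb F_p$-sheaf on $L_k$. By the Artin–Schreier sequence for the vector bundle $P\otimes\mathcal O$, we have $H^2(\Pi,P)=0$, so $\rho$ lifts.

The same sequence identifies $H^1(\Pi,P)$ with the cokernel of a map $y\mapsto\Theta y^{(p)}-y$ on $k[t]^a$, with $\Theta\in\mathrm{GL}_a(k[t])$. This map sends a vector of large degree $i$ to one of degree at least $pi-O(1)$, so the cokernel is infinite. Restriction of $H^1$ to $\Pi^0$ has finite kernel. The lifts $\varphi$ therefore have infinitely many different restrictions to $\Pi^0$.

The restrictions with $\varphi(\Pi^0)\cap P=1$ factor through $\rho(\Pi^0)$, and so are finite in number. For any other lift, $\varphi(\Pi^0)\cap P$ is a nonzero $G/P$-submodule of $P$, hence equals $P$. Such a lift is surjective and has $\varphi(\Pi^0)=p(G)$. ∎

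The rest adapts the classical reduction of Shafarevich's theorem to split extensions.

**Induction Lemma.** *Suppose that $G/p(G)$ is cyclic and $G$ does not occur. Suppose that every proper subgroup or quotient $U$ of $G$ with $U/p(U)$ cyclic does occur. Then $G$ has no nontrivial normal $p$-subgroup, and the solvable radical $R$ of $p(G)$ lies in $\Phi(G)$.*

The first assertion is the Wild Kernel Lemma. For the second, suppose that $R_0=R\cap\Phi(G)$ differs from $R$. Choose a minimal normal subgroup $R_1/R_0$ of $G/R_0$ inside $R/R_0$. It is an $\ell$-group for some prime $\ell$. By the Frattini argument, a Sylow $\ell$-subgroup of $R_1$ is normal in $G$. It is not contained in $\Phi(G)$, and $\ell\ne p$.

Let $Q\subset p(G)$ be minimal among normal $\ell$-subgroups of $G$ not contained in $\Phi(G)$. Let $U$ be a minimal subgroup with $G=QU$, so that $U\neq G$.

The normal subgroup $Q\,p(U)$ contains a Sylow $p$-subgroup of $G$, and so equals $p(G)$. If $x\in U$ generates $G/p(G)$, then minimality gives $U=p(U)\langle x\rangle$. Hence $U$ occurs.

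Put $Q_1=[Q,p(U)]$, a normal subgroup of $G$. The group $Q_1p(U)$ is normal of $\ell$-power index in the quasi-$p$ group $p(G)$, so it equals $p(G)$. Therefore $G=Q_1U$, and the minimality of $Q$ gives $Q_1=Q$. By the Split Extension Theorem $Q\rtimes U$ occurs. So does its quotient $G$, which is a contradiction. ∎

The Fourth Corollary follows at once. For the Solvable Theorem, take a solvable counterexample $G$ of least order. The lemma gives $p(G)\subset\Phi(G)$. Then $p(G)$ is nilpotent and quasi-$p$, hence a $p$-group, hence trivial. Thus $G$ is cyclic of order prime to $p$, and it occurs as an extension of constants. This contradiction proves the Solvable Theorem. The First Corollary is its case $G=p(G)$ and $k=\mathbb F_p$.

For the Second Corollary, let $N$ be the given group, and put $G=p(N\wr\mathbb Z/p)=N_1\rtimes\mathbb Z/p$. The group $N_1\subset N^p$ contains every $(x,x^{-1},1,\dots,1)$, so it maps onto $N$. Realize $G$ by the First Corollary, and substitute $t^{|N_1|}$ for $t$. The covering stays geometrically connected, and by Abhyankar's Lemma its inertia groups become $p$-groups. It is then everywhere unramified over its quotient by $N_1$, which is a curve $y^p-y=f(x)$.

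For the Third Corollary, the Wild Kernel Lemma lets us assume $p\nmid|N|$. Then $p(G)=[N,p(H)]\,p(H)$, so $N=[N,p(H)]$. Now apply the Split Extension Theorem to the Sylow subgroups of $N$, one after another. The stated examples of $H$ are quotients of $\Pi$ by [EP, Theorem 1], and the image of $\Pi^0$ in them is necessarily the alternating group.
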